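\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\AC}{\mathcal A}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\ds}{\,ds}
\newcommand{\dx}{\,dx}
\DeclareMathOperator{\Thi}{Thi}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Curve-shortening flow of thick knots and links]{Curve-shortening flow of thick knots and links:\\ A minimizing movement approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

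\begin{document}

\begin{abstract}
We prove that the knot tightening flow, the $L^2$-gradient flow of length among links of thickness at least one, is globally well posed. From every such link there is exactly one solution. It depends Lipschitz continuously on the initial link, and a minimizing movement scheme approximates it with rate $\tau^{1/2}$. Knots and non-split links subconverge to ropelength-critical configurations. We also show that a critical link is determined by finitely many of its points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the steepest descent of length among closed curves that form the core of an embedded tube of unit radius. Let $M$ be a disjoint union of finitely many copies of $\RR/\ZZ$, with parameter $x$. The \emph{thickness} $\Thi(\gamma)$ of an immersion $\gamma\in W^{2,\infty}(M;\RR^3)$ is the reach of its image if $\gamma$ is injective, and zero otherwise. Our admissible links are
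\begin{equation*}
\AC:=\{\gamma\in W^{2,\infty}(M;\RR^3)\colon \abs{\gamma_x}\text{ is a positive constant on each component},\ \Thi(\gamma)\ge1\},
\end{equation*}
and the energy is the total length $\Len(\gamma)$. Every embedded $C^{1,1}$ link lies in $\AC$ after a dilation and a reparametrization.

The shortest elements of $\AC$ of a given link type are called \emph{tight}, and their length is the \emph{ropelength} of the type. They serve as models for knotted ropes and polymers \cite{Katritch,LSDR}. Tight links exist \cite{CKS,GMSM}, and their equilibrium conditions are studied in \cite{SM,CFKS}. Few are known explicitly, so most information about their shape comes from simulations that pull a rope tight \cite{Pieranski,ACPR}. The algorithm of Ashton, Cantarella, Piatek and Rawdon \cite{ACPR} moves a polygon along the projection of the negative length gradient onto the cone of motions allowed by the thickness constraint. We settle the question of whether this motion exists for curves, and whether the initial curve determines it.

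To our knowledge, not even short-time existence was known once the constraint is active. The existing results on flows of knots concern differentiable energies. The $L^2$-gradient flows of the M\"obius energy and of O'Hara's energies are treated in \cite{He,Blatt1,Blatt2}. For tangent-point energies and integral Menger curvature there are gradient flows in Sobolev metrics \cite{KSSM,MSM,FSSM,DF}. The present problem is of a different kind. Thickness is not differentiable, and bounding it from below imposes a pointwise curvature bound together with a nonconvex self-contact condition. The flow does not smooth the curve, and the $L^2$ metric does not control the quantities being constrained.

Write $T$ for the unit tangent, $s$ for arclength, $\kappa=T_s$ for the curvature vector and $\xi^\perp$ for the normal part of a vector field $\xi$. The flow we construct is
\begin{equation}\label{eq:flow}
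\gamma_t^\perp=G(\gamma),
\end{equation}
where $G(\gamma)$ is the $L^2(ds)$-projection of $\kappa$ onto the closed convex cone generated by the normal parts of the variations that keep $\Thi\ge1$. As long as $\Thi>1$, this is the curve-shortening flow. In general the normal velocity $V=\gamma_t^\perp$ solves
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
&V=\big((1-2\varphi)T-(\varphi\kappa)_s\big)_s+\Omega,\\
&\varphi\ge0,\qquad \varphi\,(1-\abs{\kappa})=0,
\end{aligned}
\right.
\end{equation}
where $\varphi$ and $\varphi\kappa$ are Lipschitz in $s$, and $\Omega$ is a repulsive force acting between points where the tube touches itself. We prove the following, with no assumption on the initial link beyond $\gamma_0\in\AC$.
\begin{itemize}
\item There is exactly one solution on $[0,\infty)$, and it depends Lipschitz continuously on $\gamma_0$ (Theorems \ref{thm:existence} and \ref{thm:unique}).
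\item Equation \eqref{eq:flow} holds at every time, with the time derivative taken from the right (Theorem \ref{thm:steepest}).
\item Knots and non-split links subconverge to critical links of the same type (Theorem \ref{thm:asymptotics}). Hence the homotopy type of the sublevel sets of ropelength changes only at critical values (Corollary \ref{cor:morse}).
\item Critical links of bounded length, and in particular tight links, are determined by a bounded number of their points (Theorem \ref{thm:finite}).
\end{itemize}
We do not prove that the whole trajectory converges as $t\to\infty$, and we do not treat polygonal discretizations.

The solution is obtained from De Giorgi's minimizing movements \cite{Ambrosio}. With time step $\tau$, we minimize at each step
\begin{equation*}
\gamma\mapsto\Len(\gamma)+\frac1{2\tau}\int_M\abs{(\gamma-\tilde\gamma)^\perp}^2\ds ,
\end{equation*}
where $\tilde\gamma$ is the previous link, and $\perp$ and $ds$ refer to $\tilde\gamma$. The key idea is taken from Badal's work \cite{Badal} on an open elastic curve with repelling endpoints. One minimizes among curves of constant speed and charges only normal displacement. A symmetric coupling identity then recovers the tangential displacement from the normal one. Our Lemmas \ref{lem:coupling} and \ref{lem:variations} adapt this identity and the reparametrized variations of \cite{Badal} to closed curves.

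In \cite{Badal} a bending term supplies the compactness needed to pass to the limit. There is no such term here. Instead we use the constant speed constraint a second time. It turns the curvature bound into the inequality $\abs{\gamma_{xx}}\le\abs{\gamma_x}^2$, whose right side is constant in $x$ and, by the coupling identity, is Lipschitz in $\gamma$ for the $L^2$ norm. This leads to our main estimate, Theorem \ref{thm:convex}: length is semiconvex on $\AC$ with respect to $L^2$, with a gain of one derivative. The possible compression $1-2\varphi<0$ in \eqref{eq:system} is compensated by the bending stiffness $\varphi$. Existence, uniqueness and the rate of convergence all follow from this estimate. The way we use it is modelled on the theory of convex and nearly convex evolutions in Hilbert spaces \cite{Brezis,DMT}, although our metric is degenerate and depends on the curve.

The stationary form of \eqref{eq:system} is the balance equation of Cantarella, Fu, Kusner and Sullivan \cite{CFKS}. We follow them in using a Kuhn--Tucker argument with dilations as a constraint qualification. They obtain this form of the equation under an a priori regularity assumption (``regulated kinks''). We test with all $W^{2,\infty}$ fields rather than smooth ambient ones, which is still legitimate for minimizers, and we need no such assumption.

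The simplest example is a round circle of radius $R_0\ge1$. It shrinks with radius $(R_0^2-2t)^{1/2}$ until the radius equals one, and then it stops. From that time on, \eqref{eq:system} holds with $\varphi\equiv1$ and $\Omega=0$.

\section{Notation and minimizing movement}

We write $\norm{\cdot}$ for the norm of $L^2(M,dx)$. For a function $g$ on $M$, $\overline g$ is the locally constant function given by its mean on each component. For $\gamma\in\AC$ we put $L_\gamma:=\abs{\gamma_x}$, so that $ds=L_\gamma\dx$ and $\gamma_{xx}=L_\gamma^2\kappa$. The arclength distance between $x$ and $y$ is $d_\gamma(x,y)$, which is infinite for points on different components. We abbreviate $\Delta g(x,y):=g(x)-g(y)$ and set
\begin{equation*}
A(z):=\abs z\,\mathrm{Id}-\frac{z\otimes z}{\abs z},\qquad\text{so that}\qquad A(\gamma_x)\xi\dx=\xi^\perp\ds .
\end{equation*}
The map $A$ is Lipschitz, and smooth away from $0$.

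Let $\AC_\Lambda:=\{\gamma\in\AC\colon\Len(\gamma)\le\Lambda\}$. Positive constants $c$ and $C$ depend only on $\Lambda$ unless we say otherwise. By Fenchel's theorem and Lemma \ref{lem:thick}(ii) below, $2\pi\le L_\gamma\le\Lambda$ and $\abs{\gamma_{xx}}\le\Lambda^2$ on $\AC_\Lambda$. We use two elementary interpolation inequalities. For every $\varepsilon>0$,
\begin{equation}\label{eq:interp1}
\norm g_\infty\norm g_{H^1}\le\varepsilon\norm{g_x}^2+C(\varepsilon)\norm g^2 .
\end{equation}
If $\abs{g_{xx}}\le2\Lambda^2$, then
\begin{equation}\label{eq:interp2}
\norm{g_x}\le C\norm g^{1/2},\qquad\norm{g_x}_\infty\le C\norm g^{1/4}.
\end{equation}
In particular, the $L^2$ and $C^1$ topologies agree on $\AC_\Lambda$.

\begin{definition}\label{def:feasible}
Let $\gamma\in\AC$. A field $\xi\in W^{2,\infty}(M;\RR^3)$ is \emph{feasible} if $\Thi(\gamma+\varepsilon\xi)\ge1$ for all sufficiently small $\varepsilon>0$. We denote by $\VV(\gamma)$ the set of normal fields $f\in L^2$ such that
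\begin{equation}\label{eq:VI}
\int_M(f-\kappa)\cdot\xi\ds\ge0\qquad\text{for every feasible }\xi .
\end{equation}
The link $\gamma$ is \emph{critical} if $0\in\VV(\gamma)$.
\end{definition}

The first variation of length is $-\int\kappa\cdot\xi\ds$, so tight links are critical. The set $\VV(\gamma)$ is closed and convex, and it contains $\kappa$. By Moreau's decomposition, its element of least $L^2(ds)$ norm is the projection $G(\gamma)$ in \eqref{eq:flow}.

\begin{definition}\label{def:flow}
A \emph{tightening flow} is a map $\gamma\in H^1_{\rm loc}([0,\infty);L^2(M;\RR^3))$ with values in $\AC$ and locally bounded length such that, for a.e.\ $t$,
\begin{equation*}
\gamma_t^\perp\in\VV(\gamma(t)),\qquad\overline{\gamma_t\cdot\gamma_x}=0 .
\end{equation*}
\end{definition}

The last condition only fixes the base points. It can always be arranged by a time-dependent shift of $x$ on each component.

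For $\gamma\in\AC$ define the compact set of contacts
\begin{equation*}
S:=\{(x,y)\colon d_\gamma(x,y)\ge\pi,\ \abs{\Delta\gamma(x,y)}=2\}
\end{equation*}
and the linearized constraints
\begin{equation*}
K\xi:=2\abs\kappa^2\,T\cdot\xi_s-\kappa\cdot\xi_{ss}\in L^\infty(M),\qquad B\xi:=\Delta\gamma\cdot\Delta\xi\in C(S).
\end{equation*}
The next lemma collects the facts on thickness that we need. Its first two parts are well known, and the proof is in the appendix.

\begin{lemma}[Thickness]\label{lem:thick}
Let $\gamma\in W^{2,\infty}(M;\RR^3)$ be an immersion.
\begin{enumerate}
\item[(i)] If $\abs\kappa\le\lambda$ a.e., then $\abs{\Delta\gamma}\ge\frac2\lambda\sin(\lambda d_\gamma/2)$ wherever $d_\gamma\le2\pi/\lambda$.
\item[(ii)] $\Thi(\gamma)\ge1$ if and only if $\abs\kappa\le1$ a.e.\ and $\abs{\Delta\gamma}\ge2$ wherever $d_\gamma\ge\pi$. Bounded subsets of $\AC_\Lambda$ are relatively compact in $\AC_\Lambda$ for the $C^1$ topology.
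\item[(iii)] Let $\gamma\in\AC$. If $\essinf\big(\frac12(1-\abs\kappa^2)+K\xi\big)>0$ and $B\xi>0$ on $S$, then $\xi$ is feasible. If $\xi$ is feasible, then $K\xi\ge0$ a.e.\ on $\{\abs\kappa=1\}$ and $B\xi\ge0$ on $S$.
\end{enumerate}
\end{lemma}

\subsection{Scheme}

We first show that, between links of constant speed, the normal displacement controls the whole displacement up to a shift of base points. Put
\begin{equation*}
N_\gamma(\xi):=\int_MA(\gamma_x)\xi\cdot\xi\dx+\norm{\overline{\xi\cdot\gamma_x}}^2 .
\end{equation*}

\begin{lemma}[Coupling]\label{lem:coupling}
Let $\gamma,\sigma\in\AC_\Lambda$ and $\xi:=\sigma-\gamma$. Then
\begin{equation}\label{eq:lengthLip}
\norm{L_\sigma-L_\gamma}_\infty\le C\norm\xi .
\end{equation}
There is $\delta=\delta(\Lambda)>0$ such that $\norm\xi\le\delta$ implies $\gamma_x\cdot\sigma_x\ge1$ and
\begin{equation}\label{eq:coercive}
\norm\xi^2\le C\,N_\gamma(\xi).
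\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:coupling}]
The function $a:=\xi\cdot(\gamma_x+\sigma_x)$ satisfies
\begin{equation*}
a_x=L_\sigma^2-L_\gamma^2+\xi\cdot(\gamma_{xx}+\sigma_{xx}),\qquad\overline a=2\,\overline{\xi\cdot\gamma_x}.
\end{equation*}
Taking means in the first identity gives $L_\sigma^2-L_\gamma^2=-\overline{\xi\cdot(\gamma_{xx}+\sigma_{xx})}$, and hence \eqref{eq:lengthLip}.

Since $\gamma_{xx}$ is normal to $\gamma$ and $\sigma_{xx}$ is normal to $\sigma$, we have
\[
\abs{\xi\cdot(\gamma_{xx}+\sigma_{xx})}\le C(\abs{\xi^\perp}+\abs{\xi_x}\abs\xi),
\]
where $\perp$ refers to $\gamma$. Therefore $\norm a_\infty\le CN_\gamma(\xi)^{1/2}+C\norm{\xi_x}_\infty\norm\xi$. Using $2\xi\cdot\gamma_x=a-\xi\cdot\xi_x$ and \eqref{eq:interp2}, we get
\[
\norm\xi\le CN_\gamma(\xi)^{1/2}+C\norm\xi^{5/4}.
\]
This gives \eqref{eq:coercive} for small $\delta$. The bound on $\gamma_x\cdot\sigma_x$ also follows from \eqref{eq:interp2}.
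\end{proof}

Fix $\gamma_0\in\AC$ and $\Lambda\ge\Len(\gamma_0)+1$. For $\tilde\gamma\in\AC_\Lambda$ let
\begin{align*}
\AC(\tilde\gamma)&:=\{\gamma\in\AC_\Lambda\colon\norm{\gamma-\tilde\gamma}\le\delta,\ \overline{\gamma\cdot\tilde\gamma_x}=0\},\\
D(\gamma,\tilde\gamma)&:=\frac12\int_MA(\tilde\gamma_x)(\gamma-\tilde\gamma)\cdot(\gamma-\tilde\gamma)\dx .
\end{align*}
Note that $\tilde\gamma\in\AC(\tilde\gamma)$, because $\overline{\tilde\gamma\cdot\tilde\gamma_x}=0$. The scheme is
\begin{equation}\label{eq:scheme}
\gamma_0^\tau=\gamma_0,\qquad\gamma^\tau_{n+1}\in\argmin_{\gamma\in\AC(\gamma_n^\tau)}\Big\{\Len(\gamma)+\frac1\tau D(\gamma,\gamma_n^\tau)\Big\}.
\end{equation}

\begin{theorem}[Existence of the discrete evolution]\label{thm:steps}
Each minimum in \eqref{eq:scheme} is attained, and
\begin{equation}\label{eq:steps}
\Len(\gamma^\tau_{n+1})\le\Len(\gamma^\tau_n)\le\Lambda-1,\qquad\norm{\gamma^\tau_{n+1}-\gamma^\tau_n}\le C\tau .
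\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:steps}]
The set $\AC(\gamma_n^\tau)$ is nonempty and compact in $C^1$, and the functional is continuous on it. Let $\zeta:=\gamma^\tau_{n+1}-\gamma^\tau_n$. The constraint gives $N_{\gamma_n^\tau}(\zeta)=2D(\gamma_{n+1}^\tau,\gamma_n^\tau)$. Comparison with $\gamma_n^\tau$ and Lemma \ref{lem:coupling} yield
\begin{equation*}
\frac c\tau\norm\zeta^2\le\frac1\tau D(\gamma^\tau_{n+1},\gamma^\tau_n)\le\Len(\gamma_n^\tau)-\Len(\gamma^\tau_{n+1})\le C\norm\zeta ,
\end{equation*}
which proves \eqref{eq:steps}.
\end{proof}

From now on $\tau\le\tau_0(\Lambda)\le1$ is so small that $C\tau\le\delta/2$ in \eqref{eq:steps}. The constraints $\Len\le\Lambda$ and $\norm{\gamma-\tilde\gamma}\le\delta$ are then inactive at every step.

\subsection{Compactness}

The aim of this subsection is a form of the Euler--Lagrange condition for \eqref{eq:scheme} that survives weak convergence of the velocities. We start by restoring constant speed after an additive variation.

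\begin{lemma}[Admissible variations]\label{lem:variations}
Let $\tilde\gamma\in\AC_\Lambda$ and $\gamma\in\AC(\tilde\gamma)$. There is a linear map $q\colon L^1(M;\RR^3)\to L^\infty(M)$ of norm at most $C$, with $q[\xi]=q[\xi^\perp]$, that has the following property. If $\xi$ is feasible at $\gamma$, then for small $\varepsilon>0$ the link $\gamma+\varepsilon\xi$ has a reparametrization $\omega_\varepsilon\in\AC$ with $\overline{\omega_\varepsilon\cdot\tilde\gamma_x}=0$ and
\begin{equation*}
\frac{\omega_\varepsilon-\gamma}\varepsilon\to R\xi:=\xi^\perp+q[\xi]\gamma_x\qquad\text{uniformly as }\varepsilon\downarrow0 .
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:variations}]
We work on one component. Let $P_\varepsilon$ be the inverse of
\[
x\mapsto\frac{\int_0^x\abs{\gamma_x+\varepsilon\xi_x}}{\int_0^1\abs{\gamma_x+\varepsilon\xi_x}} .
\]
It is $C^1$ in $(\varepsilon,x)$, and $(\gamma+\varepsilon\xi)\circ P_\varepsilon$ has constant speed. Differentiating and integrating by parts gives
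\begin{equation*}
\partial_\varepsilon P_\varepsilon|_{\varepsilon=0}=\frac1{L_\gamma^2}\Big(x\int_0^1\gamma_x\cdot\xi_x-\int_0^x\gamma_x\cdot\xi_x\Big)=-\frac{\gamma_x\cdot\xi}{L_\gamma^2}+q_0+\mathrm{const},
\end{equation*}
where $q_0(x):=L_\gamma^{-2}\big(\int_0^x\gamma_{xx}\cdot\xi-x\int_0^1\gamma_{xx}\cdot\xi\big)$.

Since $\overline{\gamma_x\cdot\tilde\gamma_x}\ge1$, the implicit function theorem provides a $C^1$ function $b(\varepsilon)$ with $b(0)=0$ such that $\omega_\varepsilon(x):=(\gamma+\varepsilon\xi)(P_\varepsilon(x+b(\varepsilon)))$ satisfies $\overline{\omega_\varepsilon\cdot\tilde\gamma_x}=0$. Its derivative at $\varepsilon=0$ is $\xi^\perp+q\gamma_x$, where $q-q_0$ is the constant determined by $\overline{(\xi^\perp+q\gamma_x)\cdot\tilde\gamma_x}=0$. Both $q_0$ and this constant are linear in $\xi^\perp$ and bounded by $C\norm\xi_{L^1}$.
\end{proof}

Next we identify the multipliers behind \eqref{eq:VI}. Equation \eqref{eq:balance} is the weak form of \eqref{eq:system}, with $\int\xi\cdot d\Omega=\int_SB\xi\,d\mu$.

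\begin{lemma}[Balance equation]\label{lem:balance}
Let $\gamma\in\AC_\Lambda$ and let $f$ be a normal field with $\norm f\le R_0$. Then $f\in\VV(\gamma)$ if and only if there are a finite measure $\mu\ge0$ on $S$ and a bounded function $\varphi\ge0$ with $\varphi(1-\abs\kappa)=0$ a.e.\ such that
\begin{equation}\label{eq:balance}
\int_Mf\cdot\xi\ds=\int_M\big((2\varphi-1)\,T\cdot\xi_s-\varphi\,\kappa\cdot\xi_{ss}\big)\ds+\int_SB\xi\,d\mu
\end{equation}
for all $\xi\in W^{2,\infty}$. In this case they can be chosen so that
\begin{equation}\label{eq:multbound}
\mu(S)+\norm{\varphi}_{W^{1,\infty}}+\norm{\varphi\kappa}_{W^{1,\infty}}\le C(\Lambda,R_0).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:balance}]
Put $\ell(\xi):=\int(f-\kappa)\cdot\xi\ds$. Equation \eqref{eq:balance} says that $\ell(\xi)=\int\varphi K\xi\ds+\int B\xi\,d\mu$. By the second part of Lemma \ref{lem:thick}(iii), it implies \eqref{eq:VI}. For the converse let $f\in\VV(\gamma)$. Constants may now depend on $R_0$.

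\textit{Separation}: Let $b:=\frac12(1-\abs\kappa^2)\ge0$. By Lemma \ref{lem:thick}(iii) and \eqref{eq:VI}, the affine subspace
\[
\{(\ell(\xi),\,b+K\xi,\,B\xi)\colon\xi\in W^{2,\infty}\}\subset\RR\times L^\infty(M)\times C(S)
\]
does not meet the open convex cone $\{(r,g,h)\colon r<0,\ \essinf g>0,\ h>0\}$. The Hahn--Banach theorem gives $\lambda\ge0$, a positive functional $\nu\in(L^\infty)^*$ and a measure $\mu\ge0$, not all zero, with
\[
-\lambda\ell(\xi)+\nu(b+K\xi)+\int B\xi\,d\mu\le0\qquad\text{for all }\xi.
\]
The linear part must vanish, and $\nu(b)=0$. By positivity, $\nu(gb)=0$ for every $g\in L^\infty$. Thus
\begin{equation}\label{eq:KT}
\lambda\ell(\xi)=\nu(K\xi)+\int_SB\xi\,d\mu,\qquad\nu(g\abs\kappa^2)=\nu(g).
\end{equation}

\textit{Total mass}: Group the components into clusters, two components being in the same cluster if a chain of contacts joins them. Each cluster has diameter at most $C$. Let $\xi_0:=\gamma-p$, where $p$ is constant on each cluster and equal to one of its points. Then $\abs{\xi_0}\le C$, $K\xi_0=\abs\kappa^2$ and $B\xi_0=4$. Hence $\lambda\ell(\xi_0)=\nu(1)+4\mu(S)$. This excludes $\lambda=0$. Normalizing $\lambda=1$, we get $\nu(1)+\mu(S)\le C$.

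\textit{Density of $\nu$}: Given $g\in L^\infty$, let $\xi$ solve $\xi_{ss}=g\kappa-\overline{g\kappa}$ with $\overline\xi=0$. Then
\[
\norm\xi_{W^{1,\infty}}+\norm{K\xi+g\abs\kappa^2}_\infty\le C\norm g_{L^1},
\]
so \eqref{eq:KT} gives $\abs{\nu(g)}\le C\norm g_{L^1}$. Therefore $\nu=\varphi\ds$ with $0\le\varphi\le C$, and $\varphi b=0$ a.e. This proves \eqref{eq:balance}.

\textit{Lipschitz bound}: Given a smooth field $\eta$, let $\xi_s=\eta-\overline\eta$ and $\overline\xi=0$. Then $\norm{\xi}_\infty+\norm{\xi_s}_{L^1}\le C\norm\eta_{L^1}$, and \eqref{eq:balance} gives $\abs{\int\varphi\kappa\cdot\eta_s\ds}\le C\norm\eta_{L^1}$. So $\varphi\kappa$ is Lipschitz with constant $C$. The same holds for $\varphi=\abs{\varphi\kappa}$.
\end{proof}

We can now prove the main estimate.

\begin{theorem}[Semiconvexity of length on thick links]\label{thm:convex}
Let $\gamma\in\AC_\Lambda$ and $f\in\VV(\gamma)$ with $\norm f\le R_0$. Then for every $\sigma\in\AC_\Lambda$
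\begin{equation}\label{eq:convex}
\Len(\sigma)-\Len(\gamma)+\int_Mf\cdot(\sigma-\gamma)\ds\ge\frac1{4\Lambda}\norm{\sigma_x-\gamma_x}^2-C(\Lambda,R_0)\norm{\sigma-\gamma}^2 ,
\end{equation}
where $ds$ refers to $\gamma$. Conversely, suppose that $\Len(\gamma)<\Lambda$ and that $f\in L^2$ is a normal field for which the left side of \eqref{eq:convex} is at least $-C'\norm{\sigma-\gamma}^2$ for all $\sigma\in\AC_\Lambda$ and some $C'$. Then $f\in\VV(\gamma)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $\xi:=\sigma-\gamma$ and $r:=L_\sigma/L_\gamma$, and let $s$ be the arclength of $\gamma$. Then
\[
\abs{\sigma_s}=r,\qquad\abs{\sigma_{ss}}\le r^2,\qquad\abs{r-1}\le C\norm\xi,
\]
the last bound by \eqref{eq:lengthLip}. We insert $\xi$ in \eqref{eq:balance} and estimate the three contributions.

\textit{Length term}: We have $2T\cdot\xi_s=r^2-1-\abs{\xi_s}^2$ and $\int(r-1)\ds=\Len(\sigma)-\Len(\gamma)$. Hence
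\begin{equation}\label{eq:term1}
\Len(\sigma)-\Len(\gamma)-\int_MT\cdot\xi_s\ds=\frac12\int_M\big(\abs{\xi_s}^2-(r-1)^2\big)\ds .
\end{equation}

\textit{Curvature term}: Where $\varphi>0$ we have $\abs\kappa=1$, and so $2\kappa\cdot\xi_{ss}\le r^4-1-\abs{\xi_{ss}}^2$. The terms of first order in $r-1$ cancel in
\begin{equation*}
2T\cdot\xi_s-\kappa\cdot\xi_{ss}\ge\tfrac12\abs{\xi_{ss}}^2-\abs{\xi_s}^2-\tfrac12(r^2-1)^2 .
\end{equation*}
Integration by parts and \eqref{eq:multbound} give
\begin{equation*}
\int_M\varphi\abs{\xi_s}^2\ds=-\int_M(\varphi_s\,\xi\cdot\xi_s+\varphi\,\xi\cdot\xi_{ss})\ds\le\frac12\int_M\varphi\abs{\xi_{ss}}^2\ds+C\norm\xi\norm\xi_{H^1}.
\end{equation*}
Consequently
\begin{equation}\label{eq:term2}
\int_M\varphi\,(2T\cdot\xi_s-\kappa\cdot\xi_{ss})\ds\ge-C\norm\xi\norm\xi_{H^1}.
\end{equation}

\textit{Contact term}: Let $(x,y)\in S$. If $d_\sigma(x,y)\ge\pi$, then $\abs{\Delta\sigma}\ge2$. Otherwise $x$ and $y$ lie on the same component and $r\pi\le d_\sigma(x,y)<\pi$. Lemma \ref{lem:thick}(i) then gives
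\[
\abs{\Delta\sigma}^2\ge4\sin^2(r\pi/2)\ge4-\pi^2(r-1)^2 .
\]
In both cases
\begin{equation}\label{eq:term3}
2B\xi=\abs{\Delta\sigma}^2-4-\abs{\Delta\xi}^2\ge-C\norm\xi_\infty^2 .
\end{equation}

By \eqref{eq:balance}, \eqref{eq:multbound} and \eqref{eq:term1}--\eqref{eq:term3}, the left side of \eqref{eq:convex} is at least
\[
\frac1{2\Lambda}\norm{\xi_x}^2-C\norm\xi_\infty\norm\xi_{H^1}.
\]
Now \eqref{eq:interp1} yields \eqref{eq:convex}.

For the converse, let $\xi$ be feasible and take $\sigma=\omega_\varepsilon$ from Lemma \ref{lem:variations} with $\tilde\gamma=\gamma$. Divide by $\varepsilon$ and let $\varepsilon\downarrow0$. Since $\Len(\omega_\varepsilon)=\Len(\gamma+\varepsilon\xi)$ and $f\cdot R\xi=f\cdot\xi$, we obtain \eqref{eq:VI}.
\end{proof}

Let $\hat\gamma^\tau$ be the piecewise affine interpolation in time of $(\gamma_n^\tau)$, and let $\gamma^\tau(t):=\gamma^\tau_{\lceil t/\tau\rceil}$.

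\begin{theorem}[Time-discrete evolution]\label{thm:discrete}
The pair $(\hat\sigma,\sigma)=(\hat\gamma^\tau,\gamma^\tau)$ satisfies, for a.e.\ $t$,
\begin{equation}\label{eq:approx1}
\sigma\in\AC_\Lambda,\quad\abs{\hat\sigma_{xx}}\le\Lambda^2,\quad\norm{\hat\sigma_t}\le C,\quad\norm{\hat\sigma-\sigma}\le C\tau,\quad\norm{\overline{\hat\sigma_t\cdot\sigma_x}}\le C\tau^{1/2},
\end{equation}
and, for all $\omega\in\AC_\Lambda$,
\begin{equation}\label{eq:approx2}
\Len(\omega)-\Len(\sigma)+\int_MA(\sigma_x)\hat\sigma_t\cdot(\omega-\sigma)\dx\ge c\norm{\omega_x-\sigma_x}^2-C\norm{\omega-\sigma}^2-C\tau .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
Write $\tilde\gamma=\gamma_n^\tau$, $\gamma=\gamma^\tau_{n+1}$ and $v=(\gamma-\tilde\gamma)/\tau$. By \eqref{eq:steps} and \eqref{eq:interp2}, we have $\norm v\le C$ and $\norm{\gamma_x-\tilde\gamma_x}\le C\tau^{1/2}$. Together with $\overline{v\cdot\tilde\gamma_x}=0$, this proves \eqref{eq:approx1}.

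Let $R$ be the operator of Lemma \ref{lem:variations}. It is bounded on $L^2$ and on $L^\infty$, and $R\xi$ depends only on $\xi^\perp$. So there is a field $f$ normal to $\gamma$, with $\norm f\le C$, such that
\begin{equation*}
\int_Mf\cdot\xi\ds=\int_MA(\tilde\gamma_x)v\cdot R\xi\dx\qquad\text{for all }\xi\in L^2 .
\end{equation*}
If $\xi$ is feasible at $\gamma$, then $\omega_\varepsilon\in\AC(\tilde\gamma)$ for small $\varepsilon$. The minimality of $\gamma$ therefore gives \eqref{eq:VI}, that is, $f\in\VV(\gamma)$.

Since $A(\gamma_x)R\xi=A(\gamma_x)\xi$ and $A$ is symmetric and Lipschitz,
\begin{equation*}
\Big|\int_Mf\cdot\xi\ds-\int_MA(\gamma_x)v\cdot\xi\dx\Big|\le C\norm{\gamma_x-\tilde\gamma_x}\norm v\norm{R\xi}_\infty\le C\tau^{1/2}\norm\xi_\infty\le C\tau+\norm\xi_\infty^2 .
\end{equation*}
Take $\xi=\omega-\gamma$. Then \eqref{eq:convex} and \eqref{eq:interp1} give \eqref{eq:approx2}.
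\end{proof}

\subsection{Convergence}

We first pass to the limit along a subsequence. Afterwards we show that the limit is unique.

\begin{theorem}[Global existence]\label{thm:existence}
For every $\gamma_0\in\AC$ there is a tightening flow with $\gamma(0)=\gamma_0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
By \eqref{eq:approx1}, \eqref{eq:interp2} and the Arzel\`a--Ascoli theorem, there is a sequence $\tau\to0$ along which $\hat\gamma^\tau$ and $\gamma^\tau$ converge in $C^1(M)$, locally uniformly in time, to a map $\gamma$ with values in $\AC_{\Lambda-1}$. Moreover $\hat\gamma^\tau_t\rightharpoonup\gamma_t$ weakly$^*$ in $L^\infty(0,\infty;L^2)$. The last bound in \eqref{eq:approx1} gives $\overline{\gamma_t\cdot\gamma_x}=0$.

Fix $\omega\in\AC_\Lambda$ and integrate \eqref{eq:approx2} over a bounded time interval. The velocity enters linearly and all other factors converge uniformly, so the inequality passes to the limit. Letting $\omega$ range over a countable $C^1$-dense subset of $\AC_\Lambda$, we find that for a.e.\ $t$ the pair $(\gamma,\gamma)$ satisfies \eqref{eq:approx2} with $\tau=0$ for all $\omega\in\AC_\Lambda$. The converse part of Theorem \ref{thm:convex} now gives $\gamma_t^\perp\in\VV(\gamma(t))$.
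\end{proof}

\begin{lemma}[Energy identity]\label{lem:energy}
Let $\gamma$ be any tightening flow with $\Len(\gamma(0))\le\Lambda-1$. Then $t\mapsto\Len(\gamma(t))$ is Lipschitz and, for a.e.\ $t$,
\begin{equation}\label{eq:energy}
\frac d{dt}\Len(\gamma)=-\int_M\abs{\gamma_t^\perp}^2\ds,\qquad\norm{\gamma_t}\le C .
\end{equation}
In particular, $(\gamma,\gamma)$ satisfies \eqref{eq:approx1} and \eqref{eq:approx2} with $\tau=0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
On a bounded time interval the length is bounded by some $\Lambda'$, so it is absolutely continuous by \eqref{eq:lengthLip}. Let $t>0$ be a time at which Definition \ref{def:flow} holds and $\gamma$ is differentiable in $L^2$. Apply \eqref{eq:convex}, with $\Lambda'$ in place of $\Lambda$, to $f=\gamma_t^\perp(t)$ and $\sigma=\gamma(t+h)$. Dividing by $h$ and letting $h\to0$ from both sides gives the identity in \eqref{eq:energy}.

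Hence $\gamma(t)\in\AC_{\Lambda-1}$ for all $t$. Applying Lemma \ref{lem:coupling} to $\gamma(t)$ and $\gamma(t+h)$ and letting $h\to0$, we get
\begin{equation*}
c\norm{\gamma_t}^2\le N_\gamma(\gamma_t)=-\frac d{dt}\Len(\gamma)\le C\norm{\gamma_t}.
\end{equation*}
This bounds $\norm{\gamma_t}$. The last claim follows from Theorem \ref{thm:convex}.
\end{proof}

\begin{theorem}[Uniqueness, stability and rate of convergence]\label{thm:unique}
Let $\gamma$ and $\sigma$ be tightening flows with initial lengths at most $\Lambda-1$. Then for all $t\ge0$
\begin{equation}\label{eq:stability}
\norm{\gamma(t)-\sigma(t)}\le Ce^{Ct}\norm{\gamma(0)-\sigma(0)}.
\end{equation}
In particular, the initial link determines the flow. Moreover, every solution of \eqref{eq:scheme} starting from $\gamma(0)$ satisfies
\begin{equation}\label{eq:rate}
\norm{\gamma(t)-\hat\gamma^\tau(t)}\le Ce^{Ct}\tau^{1/2}.
\end{equation}
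\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
We treat both claims at once. Let $(\hat\sigma,\sigma)$ be either $(\hat\gamma^\tau,\gamma^\tau)$ or a flow taken twice, with $\tau=0$ in the latter case. In both cases \eqref{eq:approx1} and \eqref{eq:approx2} hold. Put $\xi:=\sigma-\gamma$ and $\hat\xi:=\hat\sigma-\gamma$. By \eqref{eq:interp2},
\begin{equation}\label{eq:hat}
\norm{\hat\xi-\xi}\le C\tau,\qquad\norm{\hat\xi-\xi}_{H^1}^2\le C\tau .
\end{equation}
We estimate the derivative of $N(t):=N_{\gamma(t)}(\hat\xi(t))$.

\textit{Chain rule}: Let $H(z,w):=\nabla_z(A(z)w\cdot w)$ and $m:=\overline{\hat\xi\cdot\gamma_x}=\overline{\hat\sigma\cdot\gamma_x}$. Then
\begin{equation}\label{eq:chain}
N'=2\int_MA(\gamma_x)\hat\xi_t\cdot\hat\xi\dx-\int_M\gamma_t\cdot\partial_x\big[H(\gamma_x,\hat\xi)\big]\dx+2\int_Mm\,m_t\dx,
\end{equation}
where $m_t=\overline{\hat\sigma_t\cdot\gamma_x}-\overline{\hat\sigma_x\cdot\gamma_t}$. For maps that are smooth in time, this follows by an integration by parts in $x$. In our case it follows by mollification in time. Indeed, $\gamma$ and $\hat\sigma$ are Lipschitz in $t$ with values in $L^2$ and locally bounded in $W^{2,\infty}$, and $\gamma_x$ is continuous in $(x,t)$ and does not vanish.

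\textit{First term}: Add \eqref{eq:approx2} for $\gamma$, tested with $\omega=\sigma$, and \eqref{eq:approx2} for $\sigma$, tested with $\omega=\gamma$. The lengths cancel, leaving
\begin{equation*}
\int_M\big(A(\sigma_x)\hat\sigma_t-A(\gamma_x)\gamma_t\big)\cdot\xi\dx\le-c\norm{\xi_x}^2+C\norm\xi^2+C\tau .
\end{equation*}
The velocities are bounded in $L^2$. So the left side differs from $\int A(\gamma_x)\hat\xi_t\cdot\hat\xi\dx$ by at most $C\norm\xi_\infty\norm{\xi_x}+C\tau$.

\textit{Second term}: Since $\gamma_{xx}$ is bounded, $\abs{\partial_x[H(\gamma_x,\hat\xi)]}\le C\abs{\hat\xi}(\abs{\hat\xi}+\abs{\hat\xi_x})$. The second term is therefore at most $C\norm{\hat\xi}_\infty\norm{\hat\xi}_{H^1}$.

\textit{Third term}: Using $\overline{\gamma_t\cdot\gamma_x}=0$, we write
\[
m_t=\overline{\hat\sigma_t\cdot\sigma_x}-\overline{\hat\sigma_t\cdot\xi_x}-\overline{\hat\xi_x\cdot\gamma_t}.
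\]
The third term is thus at most $C\norm{\hat\xi}(\tau^{1/2}+\norm{\xi_x}+\norm{\hat\xi_x})$.

By \eqref{eq:interp1} and \eqref{eq:hat}, all the error terms are absorbed by $-c\norm{\xi_x}^2$, and we obtain $N'\le C\norm\xi^2+C\tau$.

Let $[0,t_*)$ be the maximal, possibly empty, interval on which $\norm{\hat\xi}<\delta/2$. On it $\norm\xi\le\delta$, so \eqref{eq:coercive} and \eqref{eq:hat} give $\norm\xi^2+\norm{\hat\xi}^2\le C(N+\tau)$. Set $\epsilon_0:=\norm{\hat\xi(0)}+\tau^{1/2}$. Gronwall's lemma yields
\[
\norm{\hat\xi(t)}\le C_1e^{C_1t}\epsilon_0\qquad\text{for }t<t_*,
\]
with $C_1\ge1$. If $t_*<\infty$, then $\delta/2\le C_1e^{C_1t_*}\epsilon_0$. For $t\ge t_*$ the trivial bound $\norm{\hat\xi(t)}\le\epsilon_0+Ct$ then gives $\norm{\hat\xi(t)}\le Ce^{Ct}\epsilon_0$ as well. This proves \eqref{eq:stability} and \eqref{eq:rate}.
\end{proof}

It remains to check that the flow selects the element of least norm in $\VV(\gamma)$.

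\begin{theorem}[Steepest descent at every time]\label{thm:steepest}
Let $\gamma$ be a tightening flow. For every $t\ge0$,
\begin{equation*}
\Big(\frac{\gamma(t+h)-\gamma(t)}h\Big)^\perp\to G(\gamma(t))\qquad\text{in }L^2\text{ as }h\downarrow0 ,
\end{equation*}
where $\perp$ refers to $\gamma(t)$. In particular, \eqref{eq:flow} and \eqref{eq:system} hold at every time for the right derivative. The flow is constant if and only if its initial link is critical.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:steepest}]
We may take $t=0$. Let $g:=G(\gamma(0))$ and $v_h:=(\gamma(h)-\gamma(0))/h$, and let $\norm\cdot_0$ be the $L^2(ds)$ norm of $\gamma(0)$. The fields $v_h$ are bounded in $L^2$, and $A(\gamma_x(t))\to A(\gamma_x(0))$ uniformly as $t\to0$. We use in turn Jensen's inequality, \eqref{eq:energy}, and \eqref{eq:convex} with $f=g$:
\begin{equation*}
\norm{v_h^\perp}_0^2\le\frac1h\int_0^h\!\int_M\abs{\gamma_t^\perp}^2\ds\,dt+o(1)=\frac{\Len(\gamma(0))-\Len(\gamma(h))}h+o(1)\le\norm g_0\norm{v_h^\perp}_0+o(1).
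\end{equation*}
Hence $\limsup_{h\downarrow0}\norm{v_h^\perp}_0\le\norm g_0$.

Let $w$ be a weak limit point of $v_h$. Average \eqref{eq:approx2}, with $\tau=0$, over $(0,h)$ and pass to the limit. The converse part of Theorem \ref{thm:convex} gives $w^\perp\in\VV(\gamma(0))$. Since $\norm{w^\perp}_0\le\norm g_0$, we get $w^\perp=g$, and the convergence is strong.

Equation \eqref{eq:system} is now Lemma \ref{lem:balance}. The last claim follows from Definition \ref{def:flow} and uniqueness.
\end{proof}

\section{Long-time behaviour and critical links}

The flow is continuous in $C^1$ and consists of embeddings, so it preserves the link type. Fix the type of a knot or of a non-split link. Let $\KK_b$ be the set of $\gamma\in\AC_b$ of this type with $\int_M\gamma\dx=0$. No plane separates such a link, so its diameter is at most $b$. Hence $\KK_b$ is compact in $C^1$.

For $\gamma_0\in\KK_b$ let $\Phi_t(\gamma_0)$ be the flow at time $t$, translated so that its integral over $M$ vanishes. By Theorem \ref{thm:unique} and translation invariance, $\Phi$ is a continuous semiflow on $\KK_b$.

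\begin{theorem}[Subconvergence]\label{thm:asymptotics}
Let $\gamma_0\in\KK_b$ and $\ell_\infty:=\lim_{t\to\infty}\Len(\Phi_t\gamma_0)$. Every sequence $t_j\to\infty$ has a subsequence along which $\Phi_{t_j}\gamma_0$ converges in $C^1$ to a critical link of the same type, with length $\ell_\infty$ and thickness exactly one.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:asymptotics}]
By compactness, a subsequence converges to some $\gamma_\infty\in\KK_b$. For every $h\ge0$,
\[
\Len(\Phi_h\gamma_\infty)=\lim_j\Len(\Phi_{t_j+h}\gamma_0)=\ell_\infty .
\]
By \eqref{eq:energy}, the flow starting from $\gamma_\infty$ has zero normal velocity. So $0\in\VV(\gamma_\infty)$ by Theorem \ref{thm:steepest}. If $\Thi(\gamma_\infty)>1$, the field $-\gamma_\infty$ would be feasible and would decrease length to first order, a contradiction.
\end{proof}

\begin{corollary}[Deformation of sublevel sets]\label{cor:morse}
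Let $a<b$. If no critical link of the given type has length in $[a,b]$, then the inclusion $\KK_a\subset\KK_b$ is a homotopy equivalence.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:morse}]
By Theorem \ref{thm:asymptotics}, the relatively open sets $\{\gamma\in\KK_b\colon\Len(\Phi_t\gamma)<a\}$ cover $\KK_b$. They increase with $t$, so by compactness $\Phi_{t_0}(\KK_b)\subset\KK_a$ for some $t_0$. The homotopy $(\Phi_t)_{0\le t\le t_0}$ preserves both $\KK_a$ and $\KK_b$. Thus $\Phi_{t_0}$ is a homotopy inverse of the inclusion.
\end{proof}

Tight links need not be unique, and they can occur in continuous families \cite{CKS}. Our last result shows that all such families are finite dimensional. It holds for split links as well.

\begin{theorem}[Finite determination of critical links]\label{thm:finite}
For every $\Lambda$ there is an integer $J$ with the following property. Let $Z\subset M$ consist of the points $j/J$, $0\le j<J$, on each component. Then any two critical links $\gamma,\sigma\in\AC_\Lambda$ satisfy
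\begin{equation*}
\norm{\sigma-\gamma}_{H^1}\le C\max_{x\in Z}\abs{\sigma(x)-\gamma(x)} .
\end{equation*}
In particular, the set of critical links in $\AC_\Lambda$, with the $H^1$ metric, embeds in a finite-dimensional Euclidean space by a bi-Lipschitz map.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\xi:=\sigma-\gamma$. Write \eqref{eq:convex} with $f=0$ at $\gamma$ and at $\sigma$, and add the two inequalities. This gives $\norm{\xi_x}\le C_2\norm\xi$. On the other hand,
\[
\norm\xi\le C\max_Z\abs\xi+J^{-1}\norm{\xi_x}.
\]
Choosing $J\ge2C_2$ proves the estimate. The reverse inequality follows from $H^1\subset L^\infty$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:thick}}

\textit{Proof of (i)}: Parametrize the shortest arc between the two points by arclength on $[-d/2,d/2]$. The angle between $T(s)$ and $T(0)$ is at most $\lambda\abs s\le\pi$. Hence
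\begin{equation*}
(\gamma(d/2)-\gamma(-d/2))\cdot T(0)\ge\int_{-d/2}^{d/2}\cos(\lambda s)\ds=\frac2\lambda\sin\frac{\lambda d}2 .
\end{equation*}

\textit{Proof of (ii)}: Call a pair $x\ne y$ \emph{doubly critical} if $\Delta\gamma(x,y)$ is orthogonal to both $T(x)$ and $T(y)$. We use the following standard formula. The thickness of an embedded $C^{1,1}$ link is the minimum of $1/\norm\kappa_\infty$ and of half the least value of $\abs{\Delta\gamma}$ over doubly critical pairs. See \cite{LSDR} for $C^2$ curves and \cite{CKS,CFKS} for $C^{1,1}$ curves.

Suppose that $\Thi(\gamma)\ge1$, so that $\abs\kappa\le1$. The minimum of $\abs{\Delta\gamma}$ on $\{d_\gamma\ge\pi\}$ is attained either where $d_\gamma=\pi$ or at a doubly critical pair. It is at least $2$, by (i) in the first case and by the formula in the second.

Conversely, suppose that the two conditions hold. They and (i) show that $\gamma$ is injective. For $0<d<\pi$, in arclength, $(\gamma(d)-\gamma(0))\cdot T(0)\ge\sin d>0$. So every doubly critical pair has $d_\gamma\ge\pi$, and the formula gives $\Thi(\gamma)\ge1$.

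Finally, a bounded sequence in $\AC_\Lambda$ subconverges in $C^1$ and weakly$^*$ in $W^{2,\infty}$. Constant speed and the bound $\abs{\gamma_{xx}}\le L_\gamma^2$ pass to the limit. So does the bound $\abs{\Delta\gamma}\ge2$ where $d_\gamma>\pi$. Where $d_\gamma=\pi$, it follows from (i).

\textit{Proof of (iii)}: Let $\kappa_\varepsilon$ and $d_\varepsilon$ be the curvature and the arclength distance of $\gamma_\varepsilon:=\gamma+\varepsilon\xi$. Uniformly on $M$ and $M\times M$,
\begin{equation}\label{eq:expansion}
\abs{\kappa_\varepsilon}^2=\abs\kappa^2-2\varepsilon K\xi+O(\varepsilon^2),\qquad d_\varepsilon=(1+O(\varepsilon))\,d_\gamma,
\end{equation}
and $\abs{\Delta\gamma_\varepsilon}^2=\abs{\Delta\gamma}^2+2\varepsilon\,\Delta\gamma\cdot\Delta\xi+\varepsilon^2\abs{\Delta\xi}^2$.

Assume the two strict inequalities, and let $b=\frac12(1-\abs\kappa^2)\ge0$. For $\varepsilon\le1$ we have $\abs{\kappa_\varepsilon}^2\le1-2\varepsilon(b+K\xi)+O(\varepsilon^2)$. Hence $\abs{\kappa_\varepsilon}\le\lambda:=1-c_0\varepsilon$ for some $c_0>0$ and all small $\varepsilon$.

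Consider first pairs with $d_\gamma\ge\pi$. Near $S$ we have $\Delta\gamma\cdot\Delta\xi>0$, and away from $S$ the distance $\abs{\Delta\gamma}$ exceeds $2$ uniformly. So $\abs{\Delta\gamma_\varepsilon}\ge2$ on these pairs for small $\varepsilon$. For pairs with $d_\gamma<\pi\le d_\varepsilon$ we have $\lambda d_\varepsilon=\pi+O(\varepsilon)$, and (i) gives
\[
\abs{\Delta\gamma_\varepsilon}\ge2(1+c_0\varepsilon)(1-O(\varepsilon^2))\ge2 .
\]
By (ii), $\xi$ is feasible.

Conversely, let $\xi$ be feasible. Then $\abs{\kappa_\varepsilon}\le1$, and \eqref{eq:expansion} gives $K\xi\ge0$ a.e.\ on $\{\abs\kappa=1\}$. On $S$ we have $d_\varepsilon\ge\pi-O(\varepsilon)$. So $\abs{\Delta\gamma_\varepsilon}\ge2-O(\varepsilon^2)$ there, by (i) and (ii), and therefore $B\xi\ge0$. \qed

\end{document}
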